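\documentclass[11pt,a4paper]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{enumerate}
\usepackage{hyperref}

\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\Alt}{\mathrm{Alt}}
\newcommand{\nm}[1]{\lVert#1\rVert}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{\Large\bf Cable Systems and the Instability of the Speed of Random Walks on Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a group with two finite symmetric generating sets such that the expected distance travelled by the simple random walk in $n$ steps is at most $Cn^{0.76}$ for the first set and at least $cn^{0.81}$ for the second. Thus neither the speed of a random walk nor its exponent is an invariant of the group.
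\end{abstract}

\section{Introduction}\label{sec_intro}

We write $f\lesssim g$ if $f\le Cg$, and $f\asymp g$ if $f\lesssim g\lesssim f$. Constants may depend on the group, on its generators and on the law of the walk. They never depend on the time, the scale or the starting point.

Let $G$ be an infinite finitely generated group with a word length $|\cdot|$, and let $\mu$ be a symmetric probability measure whose support is finite and generates $G$. A basic theorem of Pittet and Saloff-Coste \cite{PS00} says that the decay of the return probability $\mu^{*2n}(1_G)$ does not depend on $\mu$, up to multiplicative constants and linear changes of time. Its proof compares Dirichlet forms.

No such comparison is available for the \emph{speed}
$$L_\mu(n)=\sum_{g\in G}|g|\,\mu^{*n}(g).$$
A change of word length alters $L_\mu$ by a bounded factor, so the issue is the dependence on $\mu$. In the classical cases there is none: $L_\mu(n)\asymp n$ on non-amenable groups by \cite{Kes59}, and $L_\mu(n)\asymp\sqrt n$ on groups of polynomial growth by \cite{HS93}. The bound $L_\mu(n)\gtrsim\sqrt n$ always holds \cite{LP13}. Intermediate speeds, such as $n^{3/4}$ on $\bbZ\wr\bbZ$, were found by Erschler, see \cite{Ers03}. Amir and Vir\'ag \cite{AV17} obtained every exponent in $[3/4,1)$, and Brieussel and Zheng \cite{BZ21} obtained every sufficiently regular function between $\sqrt n$ and $n$.

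Whether the order of growth of $L_\mu$ is independent of $\mu$ is a well-known problem, recorded for instance in the introduction of \cite{BZ21}. It has been open even for the exponent, which Naor and Peres \cite{NP08} accordingly define through a supremum over generating sets. The closest negative results that we know concern other settings. For graphs and manifolds without symmetry, Lyons \cite{Lyo87} and Benjamini \cite{Ben91} showed that the Liouville property is not preserved by quasi-isometries. For finite Cayley graphs of unbounded degree, Hermon and Kozma \cite{HK24} showed the same for the order of the mixing time.

In this paper we answer the question negatively. Our first result shows that it suffices to change the weights of the generators. For $\theta\in[0,1]$, put
$$a(\theta)=\frac{11}{16}+\frac{\theta}{8},\qquad b(\theta)=\frac12+\frac{5}{20-4\theta},$$
so that $b(0)=3/4$ and $a(1)=b(1)=13/16$.

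\begin{theorem}\label{thm_main}
Let $\varepsilon>0$. There exist a finitely generated amenable group $G$ and symmetric probability measures $\mu_\theta$, $\theta\in[0,1]$, with one common finite generating support, such that
$$n^{a(\theta)-\varepsilon}\lesssim L_{\mu_\theta}(n)\lesssim n^{b(\theta)+\varepsilon}\quad\text{for all }n\ge1.$$
In particular, $L_{\mu_0}(n)\lesssim n^{3/4+\varepsilon}$ and $L_{\mu_1}(n)\gtrsim n^{13/16-\varepsilon}$.
\end{theorem}

\begin{remark}
The bounds hold at all times. Hence, for small $\varepsilon$, the exponents of $\mu_0$ and $\mu_1$ differ whether one defines them by the lower or by the upper limit of $\log L_\mu(n)/\log n$.
\end{remark}

Part of our argument resembles the method used by Devyver, Russ and Yang \cite{DRY} on fractal-like cable systems. They first determine the size of the gradients of harmonic functions at each scale, using that these functions are affine on cables and satisfy the Kirchhoff condition. They then pass to the heat flow through the Poisson equation, one scale after another. We carry out two similar steps on a cable system with three ends on whose vertices $G$ acts. The estimates that we need are one-dimensional and are proved directly, so no theorem of \cite{DRY} is invoked.

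At the $j$-th scale, the relevant harmonic function has a flux $\kappa_j$, and a change of $\theta$ changes $\kappa_j$ by a bounded factor. In \cite{DRY} the contributions of the scales are added, and a bounded factor at each scale is harmless. The new ingredient here is a word metric which multiplies them. It contains an alternating norm $\ell^\infty(\ell^1(\ell^\infty(\cdots)))$ whose depth is of order $\log n$. As a result, the distance travelled involves the product
$$\frac{\kappa_0}{\kappa_1}\cdot\frac{\kappa_2}{\kappa_3}\cdot\frac{\kappa_4}{\kappa_5}\cdots,$$
in which the bounded factors accumulate into a power of $n$.

Several ideas are borrowed. Computing speeds from resistances in a Schreier graph is the approach of \cite{AV17}. Slowing down a lamp group by placing its generators far apart, and using one such group for each scale, comes from \cite{BZ21}. Encoding infinitely many generators in one sparsely supported function, and recovering them by commutators, goes back to \cite{NN59}, see also \cite{BE14}.

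Our second result concerns simple random walks. We write $L_S$ for the speed of the uniform measure on a finite symmetric generating set $S$.

\begin{theorem}\label{thm_simple}
For any integer $N\ge2$, there exist a group, finite symmetric generating sets $S_1,\dots,S_N$ of this group, and numbers $a_1<b_1<a_2<\dots<a_N<b_N$ such that
$$n^{a_k}\lesssim L_{S_k}(n)\lesssim n^{b_k}\quad\text{for all }n\ge1\text{ and }k=1,\dots,N.$$
For $N=2$, one can take $b_1=0.76$ and $a_2=0.81$.
\end{theorem}

In particular, the speed exponent is not a quasi-isometry invariant of Cayley graphs. All our walks have sublinear speed, and so have the Liouville property \cite{KV83}. We do not decide whether the Liouville property, or the growth of the entropy, can depend on the generating set.

Section \ref{sec_Poi} contains the estimates on the cable system. The group is constructed in Section \ref{sec_group}, and its word length is bounded from both sides in Section \ref{sec_length}. Theorem \ref{thm_main} is proved in Section \ref{sec_main} and Theorem \ref{thm_simple} in Section \ref{sec_simple}.

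\section{Poisson Equation on a Cable System with Three Ends}\label{sec_Poi}

From now on, we fix an integer $p\ge\max\{2,1/\varepsilon\}$ and put
$$K=(2p)^{2p},\qquad\text{so that}\qquad K^{1/p}=4p^2.$$

Let $Y$ be the graph made of three rays $\{(k,l):l=0,1,2,\dots\}$, $k=0,1,2$, whose initial points $(k,0)$ are identified to one vertex $o$. The \emph{depth} of $y=(k,l)$ is $|y|=l$, and $B(r)=\{y:|y|\le r\}$. Given $\theta\in[0,1]$, each edge of ray $k$ has conductance $c_k$, where
$$c_1=\frac1{4(1+K^\theta)},\qquad c_2=K^\theta c_1,\qquad c_0=c_1+c_2=\frac14.$$
Let $(Y_t)_{t\ge0}$ be the Markov chain which crosses each adjacent edge with probability equal to its conductance, and otherwise does not move. It is recurrent. Let $P$ be its transition operator and $\Delta=I-P$. A function is harmonic if it is affine along the rays and satisfies the Kirchhoff condition $\sum_kc_k(u(k,1)-u(o))=0$.

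An \emph{excursion} from a vertex $x$ is the part of the trajectory between two consecutive times at which the chain is at $x$. A step during which the chain remains at $x$ counts as an excursion.

\subsection{Gradients of Harmonic Functions}

Given an integer $R\ge1$, we mark the points
\begin{equation}\label{eqn_yj}
y_{2i-1}=(2,RK^i),\qquad y_{2i}=(1,RK^i),\qquad i\ge1.
\end{equation}
The \emph{rank} of an excursion from $o$ is the largest $j$ such that it visits $y_j$, or $0$ if it visits none of these points. Let $\kappa_j$ be the probability that the rank is larger than $j$, and let $m_j=\kappa_{j-1}/\kappa_j$.

\begin{lemma}\label{lem_flux}
We have
$$\kappa_{2i}=\frac{1}{4RK^{i+1}}\quad(i\ge0),\qquad \kappa_{2i-1}=\frac{c_1+c_2/K}{RK^i}\quad(i\ge1).$$
Consequently $1\le m_j\le K$ for all $j\ge1$, and $K^\theta/2\le m_j\le2K^\theta$ for odd $j$.
\end{lemma}

\begin{proof}
The rank is larger than $j$ if and only if the excursion visits $y_{j+1}$ or $y_{j+2}$. Let $u_j(y)$ be the probability of reaching one of these two points before $o$, starting from $y$. It vanishes on ray $0$. On the cable from $o$ to $y\in\{y_{j+1},y_{j+2}\}$, it is affine with gradient $1/|y|$. Since $\kappa_j=\sum_kc_ku_j(k,1)$, the two formulas follow. For odd $j$ they give
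$$m_j=\frac{1+K^\theta}{1+K^{\theta-1}},\qquad m_jm_{j+1}=K,$$
which implies the remaining claims.
\end{proof}

In the same way, an excursion from $(0,2R)$ visits $(0,3R)$ with probability $1/(4R)$.

\subsection{The Poisson Equation}

The next lemma converts numbers of excursions into time. Let $T_n(x)=\#\{0\le t<n:Y_t=x\}$.

\begin{lemma}\label{lem_Poi}
Let $n\ge1$.
\begin{enumerate}[(1)]
\item For any $x$ on ray $0$, including $x=o$, any starting point and any integer $l\ge1$, we have $\bbP(T_n(x)\ge l\lceil6\sqrt n\rceil)\le2^{-l}$.
\item Let $Y_0=o$, and let $D_j$ be the time at which the first excursion of rank larger than $j$ ends. Then $\bbP(D_j>n/2)\lesssim1/(\kappa_j\sqrt n)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $u(y)=(|y|-|x|)_+$ on ray $0$ and $u=0$ elsewhere. Then $\Delta u=-\frac14 1_{\{x\}}$ and $P(u^2)\le u^2+\frac12$. If $Y_0=x$, it follows that
$$\bbE T_n(x)=4\bbE u(Y_n)\le4\sqrt{n/2}\le3\sqrt n.$$
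By the strong Markov property, the same bound holds for every starting point. Markov's inequality gives the case $l=1$, and the general case follows by applying the strong Markov property $l-1$ times.

(2) Let $d=\lceil\sqrt n\rceil$. On ray $k$, the function $w(k,l)=l(d-l)/(2c_k)$ solves $\Delta w=1$ for $0<l<d$ and vanishes at $l=0$ and $l=d$. So the chain started at $(k,1)$ reaches $\{o,(k,d)\}$ in expected time at most $d/(2c_k)$, and it reaches $(k,d)$ first with probability $1/d$. Hence the duration $D$ of one excursion from $o$ satisfies
$$\bbE\min\{D,n\}\le1+\sum_kc_k\Big(\frac d{2c_k}+\frac nd\Big)\lesssim\sqrt n.$$
The number of excursions up to time $D_j$ has mean $1/\kappa_j$. Wald's identity gives $\bbE\min\{D_j,n\}\lesssim\sqrt n/\kappa_j$, and we conclude by Markov's inequality.
\end{proof}

\section{The Group and the Random Walks}\label{sec_group}

\subsection{The Finite Blocks}

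For each integer $s\ge1$, we define a finite group $\Lambda_s$, called block $s$. We omit the index $s$ when only one block is involved. Put
$$R=R_s=K^{3s}+1,\qquad q=\lceil\sqrt R\rceil.$$

Consider the rooted tree of words of length at most $2s$ in the alphabet $\{1,\dots,K\}$. A word of length $2s-j$ has \emph{height} $j$. Let $X$ be the set of leaves, that is, of vertices of height $0$. Let $v_j$ be the word $1\cdots1$ of height $j$, and let $X_j$ be the set of the $K^j$ leaves below $v_j$.

For $M:X\to[0,+\infty)$, let $\nm{M}_x=M(x)$ if $x$ is a leaf. For any other vertex $v$, let
$$\nm{M}_v=\begin{cases}
\sum_w\nm{M}_w,&\text{if the height of $v$ is odd},\\
\max_w\nm{M}_w,&\text{if the height of $v$ is even},
\end{cases}$$
where $w$ runs over the children of $v$. Let $\nm M$ be the value at the root. This functional is monotone, subadditive, positively homogeneous, and invariant under the automorphisms of the tree. It satisfies
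\begin{equation}\label{eqn_sup}
\max M\le\nm M\le K^s\max M,
\end{equation}
and $\nm M=\nm M_v$ if $M$ is supported below $v$. Let $\Omega\subseteq X$ be the set of leaves reached from the root by choosing the letter $1$ at every vertex of odd height and an arbitrary letter at every vertex of even height. Then $\nm{1_\Omega}=1$.

Let $V=\{\xi\in(\bbZ/q\bbZ)^5:\xi_1+\dots+\xi_5=0\}$. We call the twenty vectors $e_a-e_b$, $a\ne b$, \emph{elementary}, and we denote by $|\xi|$ the word length that they define on $V$. We have $|\xi|\le4q$. The alternating group $\Alt(5)$ acts on $V$, transitively on the elementary vectors. For $F\in V^X$, let $\nm F$ be the value of the above functional at $x\mapsto|F(x)|$.

If $v$ is not a leaf and $g\in\Alt(K)$, let $g^{[v]}$ be the automorphism of the tree which sends $vaw$ to $vg(a)w$, for any letter $a$ and word $w$, and fixes the other vertices. These automorphisms generate the iterated wreath product $\Gamma'$ of $2s$ copies of $\Alt(K)$. Let $\Gamma=\Alt(5)^X\rtimes\Gamma'$. For a leaf $x$ and $g\in\Alt(5)$, let $g^{[x]}\in\Gamma$ be the copy of $g$ at $x$, and let $\bar g=\prod_xg^{[x]}$. The group $\Gamma$ acts on the left on the tree, through $\Gamma'$, and on $V^X$, preserving $\nm\cdot$. We define
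$$\Lambda_s=V^X\rtimes\Gamma,\qquad(F,\gamma)(F',\gamma')=(F+\gamma F',\gamma\gamma'),$$
and $z_s=((e_1-e_2)1_{\{v_0\}},1)\in\Lambda_s$.

Block $s$ has $2s+3$ \emph{sites} in $Y$. Put $A_0=\Alt(5)$ and $A_1=A_2=\Alt(K)$. A site $y$ on ray $k$ comes with a homomorphism $\varphi_y:A_k\to\Lambda_s$, as follows, where $y_j$ is given by (\ref{eqn_yj}):
$$\begin{array}{c|cccc}
y&y_j\ (1\le j\le2s)&(0,R)&(0,2R)&(0,3R)\\ \hline
\rule{0pt}{14pt}\varphi_y(g)&(0,g^{[v_j]})&(0,g^{[v_0]})&(0,\bar g)&\big((e_1-ge_1)1_\Omega,\bar g\big)
\end{array}$$
Sites of different blocks are distinct, because $R_s$ is prime to $K$ and $3R_s<R_{s+1}$. The total number $\sigma(r)$ of sites in $B(r)$ satisfies
\begin{equation}\label{eqn_sites}
\sigma(r)\lesssim(\log r)^2\quad\text{for }r\ge2.
\end{equation}

\subsection{The Group}

Permutations of $Y$ act on the right. For $k=1,2$, let $\tau_k$ translate the line formed by rays $0$ and $k$ by one step towards the end of ray $k$, and fix the other vertices. These two permutations generate Houghton's group on three rays \cite{Hou78}.

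Let $\Lambda=\prod_{s\ge1}\Lambda_s$. Consider the group of all pairs $(f,\pi)$, where $f:Y\to\Lambda$ is any function and $\pi$ is a permutation of $Y$, with the product
$$(f,\pi)(f',\pi')=\big(y\mapsto f(y)f'(y\pi),\,\pi\pi'\big).$$
We picture one \emph{token} at each vertex, and we name it after its initial position. The element $(f,\pi)$ moves token $y$ to $y\pi$ and gives it the \emph{label} $f(y)$. We write $(F_s(y),\gamma_s(y))$ for the component of this label in $\Lambda_s$.

Let $z=(f,1)$, where $f(o)=\bar z:=(z_s)_{s\ge1}$ and $f$ is trivial elsewhere. We identify $g\in A_k$ with $(f,1)$, where $f(y)=\varphi_y(g)$ at every site $y$ of ray $k$ and $f$ is trivial elsewhere. This gives a finite subgroup $A=A_0\times A_1\times A_2$. We define $G$ as the group generated by
$$A\cup\{\tau_1^{\pm1},\tau_2^{\pm1},z^{\pm1}\},$$
and $|\cdot|$ is the corresponding word length.

Let $\nu$ be the uniform measure on $A$. Let $\rho_\theta$ give mass $c_1$ to each of $\tau_1^{\pm1}$, mass $c_2$ to each of $\tau_2^{\pm1}$, and mass $1/4$ to each of $z^{\pm1}$. The measure
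$$\mu_\theta=\nu*\rho_\theta*\nu$$
is symmetric. Its support is finite, generates $G$, and does not depend on $\theta$. Since $\nu*\nu=\nu$, the measure $\mu_\theta^{*n}$ is the law of
\begin{equation}\label{eqn_word}
W_n=\alpha_0\beta_1\alpha_1\cdots\beta_n\alpha_n,
\end{equation}
where the $\alpha_t$ have law $\nu$, the $\beta_t$ have law $\rho_\theta$, and all are independent.

The position of any given token is the chain $(Y_t)$ of Section \ref{sec_Poi}. Whenever the token is at a site $y$, its label is multiplied on the right by a uniform element of the image of $\varphi_y$. If $Y_{t-1}=o$ and $\beta_t=z^{\pm1}$, its label is multiplied by $\bar z^{\pm1}$. We call this a \emph{$z$-step} of the token. If $(F,\gamma)$ is the current label in block $s$, a $z$-step adds an elementary vector to $F(\gamma v_0)$, and we say that it is \emph{located} at the leaf $\gamma v_0$.

\section{Word Length Inequalities}\label{sec_length}

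The lower bound is immediate.

\begin{lemma}\label{lem_lower}
For any $g\in G$ and $s\ge1$, we have $\sum_{y\in Y}\nm{F_s(y)}\le|g|$.
\end{lemma}

\begin{proof}
Right multiplication by a generator changes $F_s(y)$ for at most one token, which is at $o$ or at $(0,3R_s)$. The change has norm at most $1$.
\end{proof}

For the upper bound, we begin with a single block. For $0\le i\le s$, let $\Sigma_{s,i}$ be the union of the images of $\varphi_y$, where $y$ runs over $y_1,\dots,y_{2i}$ and the three sites of block $s$ on ray $0$.

\begin{lemma}\label{lem_block}
Any element $(F,\gamma)$ of the group generated by $\Sigma_{s,i}$ and $z_s$ is a product of at most $Cs^3(\nm F+K^{2i})$ elements of $\Sigma_{s,i}$.
\end{lemma}

\begin{proof}
In this proof, lengths are taken with respect to $\Sigma_{s,i}$.

\emph{Step 1: elements of $\Gamma$.} Let $v$ be a vertex of height $j$ in the subtree rooted at $v_{2i}$. A suitable product $u=g_{2i}^{[v_{2i}]}\cdots g_{j+1}^{[v_{j+1}]}$ maps $v_jw$ to $vw$ for all $w$. Hence $g^{[v]}=ug^{[v_j]}u^{-1}$ has length at most $4s+1$. Let $\Gamma_i$ be the group generated by all these $g^{[v]}$, leaves included. Each of its elements is a product with one factor for each vertex of the subtree, and so has length $\lesssim sK^{2i}$.

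\emph{Step 2: sets of norm one.} The product $\varphi_{(0,3R)}(g)\varphi_{(0,2R)}(g)^{-1}$ is the translation $(e_1-ge_1)1_\Omega$. Conjugating by the elements $\bar g$, we see that $\xi1_\Omega$ has length at most $4$ for any elementary $\xi$.

Let $U\subseteq X_{2i}$ satisfy $\nm{1_U}=1$. Each vertex of odd height has at most one child whose subtree meets $U$. Move this child to the first position, working upwards from the leaves. This gives $\delta\in\Gamma_i$ of length $\lesssim s^2\#U$ with $U\subseteq\delta\Omega$. Given $b\ne c$, choose $a\notin\{b,c\}$ and $g\in\Alt(5)$ with $g(a)=a$ and $g(b)=c$. Let $\eta=\prod_{x\in U}g^{[x]}$. For an integer $m\ge1$, let $H=m(e_a-e_b)1_{\delta\Omega}$. Then
$$\eta H-H=m(e_b-e_c)1_U,$$
and the left-hand side is a commutator of $\eta$ and $H$ in $\Lambda_s$. So $m\xi1_U$ has length $\lesssim m+s^2\#U$ for any elementary $\xi$.

\emph{Step 3: translations supported in $X_{2i}$.} Any $U\subseteq X_{2i}$ is a disjoint union of $\nm{1_U}$ sets of norm one. This follows by induction on the height. At odd height, keep all the sets obtained for the children. At even height, merge the first sets of all the children, then the second sets, and so on. By Step 2, $m\xi1_U$ has length $\lesssim m\nm{1_U}+s^2K^{2i}$.

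Now let $F'$ be supported in $X_{2i}$. Write $F'(x)=\sum_\xi m_\xi(x)\xi$, with $\xi$ elementary and integers $0\le m_\xi(x)\le|F'(x)|\le4q$. Binary expansion gives $m_\xi=\sum_l2^l1_{U_{\xi,l}}$, with $\lesssim s$ terms. By monotonicity, $2^l\nm{1_{U_{\xi,l}}}\le\nm{F'}$. Hence $F'$ has length $\lesssim s\nm{F'}+s^3K^{2i}$.

\emph{Step 4: conclusion.} Consider the elements $(F'+\xi1_\Omega,\gamma'\bar g)$, where $F'$ is supported in $X_{2i}$, $\xi\in V$, $\gamma'\in\Gamma_i$ and $g\in\Alt(5)$. They form a subgroup, since $\bar g$ normalizes $\Gamma_i$ and $\Gamma_i$ acts trivially outside $X_{2i}$. This subgroup contains $\Sigma_{s,i}$ and $z_s$, so $(F,\gamma)$ has this form. If $i=s$, we may take $\xi=0$. Otherwise, $\xi$ is the value of $F$ at any point of $\Omega\setminus X_{2i}$. In both cases $|\xi|\le\nm F$ and $\nm{F'}\le2\nm F$, and Steps 1 to 3 give the result.
\end{proof}

Next we show that a given site can be used on all the tokens of a ball at a polylogarithmic cost per token. Part (1) is known, see \cite{BCMR16}.

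\begin{lemma}\label{lem_pass}
Let $r\ge2$ be an integer.
\begin{enumerate}[(1)]
\item Any permutation supported in $B(r)$ belongs to $G$ and has length $\lesssim r\log r$.
\item Let $y\in B(r)$ be a site on ray $k$, and let $g_x\in A_k$ for $x\in B(r)$. Let $f(x)=\varphi_y(g_x)$ on $B(r)$, and let $f$ be trivial elsewhere. Then $(f,1)$ belongs to $G$ and has length $\lesssim r(\log r)^3$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) View the rays as three stacks, with $o$ the top of stack $0$. Then $\tau_k$ moves the top token of stack $0$ to the top of stack $k$. Bring the $3r+1$ tokens of $B(r)$ onto stack $0$ and number them in binary in the desired order. For each binary digit, starting with the lowest, deal these tokens to stacks $1$ and $2$ according to that digit, and then bring back one pile after the other. Each round costs $2(3r+1)$ and preserves the order inside each pile, so the tokens are sorted after $\lesssim\log r$ rounds. Finally, deal $r$ tokens back to each of stacks $1$ and $2$. All the tokens from outside $B(r)$ are then in their initial places.

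(2) Let $\tau\in\{\tau_1,\tau_2\}$ move ray $k$. By (\ref{eqn_sites}), there is an integer $r'\lesssim r(\log r)^2$ with $r'\ge2(3r+1)\sigma(2r')$. Choose distinct integers $l_x\in[0,r']$, $x\in B(r)$, such that $y\tau^{l_x-l_{x'}}$ is not a site when $x\ne x'$. This can be done greedily, because each choice excludes at most $2\sigma(2r')$ integers. Let
$$Q=\prod_{x\in B(r)}\tau^{l_x}g_x\tau^{-l_x},$$
with the factors ordered by increasing $l_x$. Then $|Q|\lesssim r'$, the permutation part of $Q$ is trivial, and the label of $Q$ at $u_x=y\tau^{-l_x}$ is $\varphi_y(g_x)$.

At most $(3r+1)\sigma(2r')$ points $u\in B(r')$ are such that some $u\tau^{l_x}$ is a site. Choose distinct points $u'_x\in B(r')$ outside this set. The label of $Q$ is trivial at these points. Let $\pi$ be the product of the disjoint transpositions $(u_x\ u'_x)$. The element $Q\pi Q^{-1}\pi$ has label $\varphi_y(g_x)$ at $u_x$, label $\varphi_y(g_x)^{-1}$ at $u'_x$, and trivial labels elsewhere. After conjugation by a permutation of $B(2r')$, it has label $\varphi_y(g_x)$ at each $x\in B(r)$, and its other nontrivial labels lie in any prescribed set of $3r+1$ points of $B(2r')\setminus B(r)$.

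Apply this to two families $(g'_x)$ and $(g''_x)$, with disjoint prescribed sets. The commutator of the two resulting elements has label $\varphi_y([g'_x,g''_x])$ at each $x\in B(r)$ and is trivial elsewhere. By (1), its length is $\lesssim r'\log r'$. Since $A_k$ is finite and perfect, each $g_x$ is a product of boundedly many commutators.
\end{proof}

We now bound the length of a word of the form (\ref{eqn_word}). For $k=1,2$, let $h_k(t)$ be the exponent sum of $\tau_k$ in $\beta_1\cdots\beta_t$, and let $h_0=-h_1-h_2$. Let $\zeta(y)$ be the sum of the signs of the $z$-steps of token $y$ up to time $n$. Given an integer $r\ge2$, we call block $s$ \emph{active} if $R_s\le6r$. In that case, $i_s$ denotes the largest $i\in\{0,\dots,s\}$ with $R_sK^i\le6r$. We then have
\begin{equation}\label{eqn_active}
s\lesssim\log r,\qquad K^{4i_s}\le K^{3s+i_s}\le6r.
\end{equation}

\begin{proposition}\label{prop_upper}
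Assume that $|h_k(t)|\le r$ for all $k$ and all $t\le n$. Then
$$|W_n|\lesssim r(\log r)^C\Big(\sqrt r+\max_y|\zeta(y)|+\max_{y,s}\nm{F_s(y)}\Big),$$
where $y$ runs over $B(5r)$, $s$ runs over the active blocks, and $F_s(y)$ refers to $W_n$.
\end{proposition}

\begin{proof}
Write $W_n=(f,1)(1,\pi)$. A token $(k,l)$ with $l>r$ is at $(k,l+h_k(t))$ at time $t$ and never visits $o$. The other tokens therefore remain in $B(2r)$. The permutation $\pi\tau_2^{-h_2(n)}\tau_1^{-h_1(n)}$ is supported in $B(r)$, so $|\pi|\lesssim r\log r$ by Lemma \ref{lem_pass}.

Consider a token $(k,l)$ with $l>5r$. Since $(l+r)/(l-r)<3/2$, it meets at most one site $y$ of each block. Its label in that block is $\varphi_y(\psi_k(|y|-l))$, where $\psi_k(h)$ is the ordered product of the $A_k$-components of the $\alpha_t$ with $h_k(t)=h$. Put $\tau_0=\tau_1^{-1}$ and
$$(f_0,1)=\prod_{k=0}^2\ \prod_{h=-r}^r\tau_k^h\psi_k(h)\tau_k^{-h}.$$
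This element has length $\lesssim r$, and $f_0=f$ outside $B(5r)$. For $y\in B(5r)$, the label $f_0(y)$ is a product of at most $\sigma(6r)$ elements, each coming from a site in $B(6r)$.

It remains to produce $f_0^{-1}f$, which is supported in $B(5r)$. On this ball, write
$$f_0(y)^{-1}f(y)=f_0(y)^{-1}\cdot\bar z^{\,\zeta(y)}\cdot f_1(y).$$
Bringing the tokens to $o$ one after another, we produce the middle factors at a total cost $\lesssim r+\sum_y|\zeta(y)|$.

The tokens of $B(5r)$ remain in $B(6r)$. Hence $f_1(y)$ is trivial in every inactive block. In an active block $s$, it belongs to the group generated by $\Sigma_{s,i_s}$ and $z_s$, and its translation part has norm at most $|\zeta(y)|+\nm{F_s(y)}$. By Lemma \ref{lem_block} and (\ref{eqn_active}), both $f_0(y)^{-1}$ and $f_1(y)$ are therefore products of at most
$$\ell=C(\log r)^4\Big(\sqrt r+\max_y|\zeta(y)|+\max_{y,s}\nm{F_s(y)}\Big)$$
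elements coming from sites in $B(18r)$. We produce the first factors of all the tokens, then the second factors, and so on. Each round takes at most $\sigma(18r)$ applications of Lemma \ref{lem_pass} (2), one for each site. The total cost is $\lesssim\ell r(\log r)^5$.
\end{proof}

\section{Proof of Theorem \ref{thm_main}}\label{sec_main}

We first study one token and one block $s$, with ranks defined by $R=R_s$. From the first visit of the token to $o$, cut the sequence of its excursions from $o$ after each excursion of rank larger than $j$. We call the resulting pieces \emph{$j$-stays}. Each $j$-stay is a union of consecutive $(j-1)$-stays.

Let $j\le2s$, and let $(F,\gamma)$ be the current label in block $s$. An excursion of rank at most $j$ multiplies $\gamma$ by an element which fixes all the vertices of height $j$. So the vertex $\gamma v_j$ is the same at the beginning of all the excursions of a $j$-stay. We call it the \emph{location} of the stay.

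\begin{proposition}\label{prop_stays}
Let $0\le i\le s$, and let a token start at $o$ with an arbitrary label. Consider the $0$-stays contained in its first $2i$-stay. Let $N(x)$ be the number of those located at the leaf $x$. Let $U$ be the set of locations of those which contain at least $R$ $z$-steps. Then
$$\big(\bbE\nm N^p\big)^{1/p}\le K^{(\theta+2/p)i},\qquad\bbE\nm{1_U}\ge\frac12K^{(\theta-1/p)i}.$$
\end{proposition}

\begin{proof}
We include in each excursion the letters $\alpha_t,\beta_t$ used during it. The excursions are independent and identically distributed. Let $\calF_j$ be generated by the subsequence of the excursions of rank larger than $j$, listed in order, without their indices in the full sequence. Then $\calF_j\subseteq\calF_{j-1}$, and the strings of excursions which precede the successive terms of this subsequence are independent of $\calF_j$.

For a vertex $v$ of height $j\le2i$, let $N_v$ be the number of $j$-stays located at $v$ and contained in the first $2i$-stay. It is $\calF_j$-measurable.

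Let $j\ge1$, condition on $\calF_j$, and take one $j$-stay located at $v$. The number of $(j-1)$-stays in it is geometric on $\{1,2,\dots\}$ with mean $m_j$. An excursion of rank exactly $j$ visits $y_j$, and so acts on the children of $v_j$ by a uniform element of $\Alt(K)$. Hence the locations of these $(j-1)$-stays, except for the first, are independent and uniform among the children of $v$. For a given child $w$, let $J_w$ count the $(j-1)$-stays located at $w$, leaving out the first $(j-1)$-stay. By thinning,
\begin{equation}\label{eqn_thin}
1+J_w\text{ is geometric on $\{1,2,\dots\}$ with mean }1+\frac{m_j-1}K\le2.
\end{equation}

\emph{Upper bound.} A geometric variable $Z$ on $\{1,2,\dots\}$ with mean $m$ satisfies $\bbE[Z(Z+1)\cdots(Z+p-1)]=p!\,m^p$, so its $L^p$-norm is at most $pm$. We prove by induction on the height $j$ of $v$ that
$$\bbE\big[\nm N_v^p\,\big|\,\calF_j\big]^{1/p}\le B_jN_v,$$
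where $B_0=1$, $B_j=2pK^\theta B_{j-1}$ for odd $j$, and $B_j=2pK^{1/p}B_{j-1}$ for even $j$.

Let $j$ be odd. Minkowski's inequality, conditionally on $\calF_{j-1}$, bounds the left-hand side by
$$B_{j-1}\,\bbE\Big[\Big(\sum_wN_w\Big)^p\,\Big|\,\calF_j\Big]^{1/p}.$$
Here $\sum_wN_w$ is a sum of $N_v$ geometric variables with mean $m_j$, and $m_j\le2K^\theta$ by Lemma \ref{lem_flux}. The claim follows.

Let $j$ be even. Bounding the maximum of the $p$-th powers by their sum, we obtain
$$\bbE\big[\nm N_v^p\,\big|\,\calF_j\big]\le B_{j-1}^p\sum_w\bbE\big[N_w^p\,\big|\,\calF_j\big]\le B_{j-1}^pK(2pN_v)^p,$$
since $N_w$ is at most a sum of $N_v$ variables of the form (\ref{eqn_thin}). This completes the induction.

The location $v$ of the first $2i$-stay satisfies $N_v=1$ and $\nm N=\nm N_v$. Finally, $B_{2i}=(4p^2K^{\theta+1/p})^i=K^{(\theta+2/p)i}$.

\emph{Lower bound.} We prove by induction that
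$$\bbE\big[\nm{1_U}_v\,\big|\,\calF_j\big]\ge B'_j1_{\{N_v\ge1\}},$$
where $B'_0=1/2$, $B'_j=K^{\theta-1/p}B'_{j-1}$ for odd $j$, and $B'_j=B'_{j-1}$ for even $j$.

An excursion is a $z$-step with probability $1/2$. So, given $\calF_0$, a $0$-stay contains at least $R$ $z$-steps with probability $(1+2\kappa_0)^{-R}\ge1-2\kappa_0R\ge1/2$. This is the case $j=0$. For even $j\ge2$, it suffices to note that $N_v\ge1$ implies $N_w\ge1$ for some child $w$. Let $j$ be odd and $N_v\ge1$. By (\ref{eqn_thin}), $J_w\ge1$ with conditional probability at least $(m_j-1)/(2K)$. Hence the conditional expectation of the number of children with $N_w\ge1$ is at least
$$\max\Big\{1,\frac{m_j-1}2\Big\}\ge\frac{m_j}3\ge\frac{K^\theta}6\ge K^{\theta-1/p}.$$
This completes the induction, and $j=2i$ gives the result.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{thm_main}]
We may assume that $n$ is large. Put
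$$r=\lceil\sqrt n(\log n)^2\rceil,\qquad\omega=\frac5{10-2\theta}\ge\frac12,$$
so that $b(\theta)=(1+\omega)/2$. Fix a token $y\in B(5r)$ and an active block $s$, and write $i=i_s$ and $R=R_s$.

Expanding the label of $y$ at time $n$, we have $F_s(y)=F^z+F^\Omega$. The first term collects the contributions of the $z$-steps, and the second those of the site $(0,3R)$. Let $T(x)$ be the number of $z$-steps located at $x$ up to time $n$. Each of the following statements fails with probability $\lesssim n^{-10}$.
\begin{enumerate}[(a)]
\item $|h_k(t)|\le r$ for all $k$ and all $t\le n$.
\item The token begins at most $r$ excursions from $o$, and at most $r$ excursions from $(0,2R)$, before time $n$.
\item Each of the first $r$ $0$-stays consists of at most $R(\log n)^2$ excursions.
\item Among the first $r$ excursions from $o$, at most $r(\log n)^2/(RK^i)$ have rank larger than $2i$. Among the first $r$ excursions from $(0,2R)$, at most $r(\log n)^2/R$ visit $(0,3R)$.
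\item $|F^z(x)|\le20\sqrt{T(x)}\log n$ for all $x$, and $|\zeta(y)|\le(\sum_xT(x))^{1/2}\log n$.
\end{enumerate}
Indeed, (a) follows from Azuma's inequality and (b) from Lemma \ref{lem_Poi} (1). Statements (c) and (d) follow from Lemma \ref{lem_flux} and the sentence after its proof, by the tail bounds for geometric and binomial variables, since $r/(RK^i)\ge1/6$. For (e), let $\calG$ be the $\sigma$-algebra generated by all the letters $\alpha_t,\beta_t$, with $z$ and $z^{-1}$ identified. The positions of the tokens and the $\Gamma$-components of their labels are $\calG$-measurable. Given $\calG$, the signs of the $z$-steps are independent and symmetric. We apply Hoeffding's inequality to $\zeta(y)$, and to the coefficient of each elementary vector at each of the at most $n$ leaves with $T(x)\ge1$.

There are $\lesssim r\log r$ pairs $(y,s)$, and $|W_n|\le2n+1$. We may therefore restrict the expectation of $|W_n|$ to the event $\mathcal E$ that (a)--(e) hold for all pairs. On $\mathcal E$, we have $|\zeta(y)|\le\sqrt r\log n$. We claim that
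\begin{equation}\label{eqn_claim}
\bbE\big[\nm{F_s(y)}^p1_{\mathcal E}\big]^{1/p}\lesssim r^{\omega+1/(2p)}(\log n)^4.
\end{equation}

Suppose first that $r\ge K^{(5-\theta)s}$. Then (\ref{eqn_sup}) gives $\nm{F_s(y)}\le4qK^s\lesssim K^{5s/2}\le r^\omega$.

Suppose now that $r<K^{(5-\theta)s}$, so that $r\le R^2$. Successive visits to $(0,3R)$ which are not separated by a visit to $(0,2R)$ multiply the label in block $s$ by a single element of the image of $\varphi_{(0,3R)}$. Together they add to $F^\Omega$ a term of norm at most $1$. By (b) and (d), on $\mathcal E$,
$$\nm{F^\Omega}\le1+\frac rR(\log n)^2\lesssim\sqrt r(\log n)^2.$$
Also by (b) and (d), the $z$-steps up to time $n$ lie in the first
$$\ell=1+\lfloor r(\log n)^2/(RK^i)\rfloor$$
$2i$-stays. Let $N^{(1)},\dots,N^{(\ell)}$ be the counting functions of Proposition \ref{prop_stays} for these stays. By (c), $T\le R(\log n)^2\sum_lN^{(l)}$. This sum is integer-valued, so (e) gives, on $\mathcal E$,
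$$\nm{F^z}\le20\sqrt R(\log n)^2\sum_{l=1}^\ell\nm{N^{(l)}}.$$
By the strong Markov property and Proposition \ref{prop_stays},
$$\bbE\big[\nm{F^z}^p1_{\mathcal E}\big]^{1/p}\lesssim K^{2i/p}(\log n)^4\,I,\qquad\text{where }I=\frac{rK^{\theta i}}{\sqrt RK^i}.$$
We have $K^{2i/p}\lesssim r^{1/(2p)}$ by (\ref{eqn_active}). If $i=s$, then
$$I\le rK^{-(5/2-\theta)s}\le r^{1-(5/2-\theta)/(5-\theta)}=r^\omega.$$
If $i<s$, then $r\asymp K^{3s+i}$ and $I\asymp K^{3s/2+\theta i}$. The inequality $3s/2+\theta i\le\omega(3s+i)$ is affine in $i$. It holds at $i=0$ because $\omega\ge1/2$, and at $i=s$ because $(3/2+\theta)(5-\theta)\le10$ on $[0,1]$. So $I\lesssim r^\omega$ again, and (\ref{eqn_claim}) is proved.

We now apply Proposition \ref{prop_upper} and bound the maximum over $(y,s)$ by the $\ell^p$-norm. This gives
$$\bbE|W_n|\lesssim r^{1+\omega+3/(2p)}(\log n)^C\lesssim n^{b(\theta)+1/p}\le n^{b(\theta)+\varepsilon}.$$
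We may take $p\ge6$. The speed is then sublinear, so $G$ is amenable by Kesten's theorem \cite{Kes59}.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{thm_main}]
Again we may assume that $n$ is large. Let $C_0$ be a large constant, and let $s$ be the largest integer with
$$C_0K^{(4+6/p)s}\le\sqrt n.$$
Consider a token started at $o$, and apply Proposition \ref{prop_stays} with $i=s$. Its first $2s$-stay ends at the time $D_{2s}$ of Lemma \ref{lem_Poi}. Since $1/\kappa_{2s}\asymp K^{4s}$, we can choose $C_0$ so that $\bbP(D_{2s}>n/2)\le K^{-6s/p}/16$. As $1_U\le N$ and $p\ge2$, the Cauchy-Schwarz inequality yields
\begin{equation}\label{eqn_complete}
\bbE\big[\nm{1_U}1_{\{D_{2s}\le n/2\}}\big]\ge\frac12K^{(\theta-1/p)s}-\frac14K^{(\theta+2/p)s}K^{-3s/p}=\frac14K^{(\theta-1/p)s}.
\end{equation}

Now let $y$ be any token, and let $\calG$ and $T(x)$ be as in the previous proof. We claim that, at time $n$,
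\begin{equation}\label{eqn_anti}
\bbE\big[|F_s(y)(x)|\,\big|\,\calG\big]\gtrsim\sqrt R\quad\text{whenever }T(x)\ge R.
\end{equation}
Indeed, we can select $m=\lceil R/20\rceil$ of the $z$-steps located at $x$ which add the same elementary vector, multiplied by their signs. Condition on all the other signs. Then one coordinate of $F_s(y)(x)$ equals $c+Z$ modulo $q$, where $c$ is a constant and $Z$ is a sum of $m$ independent signs. Thus $|F_s(y)(x)|\ge\mathrm{dist}(c+Z,q\bbZ)$. If $Z'$ is an independent copy of $Z$, then
$$2\,\bbE\,\mathrm{dist}(c+Z,q\bbZ)\ge\bbE\,\mathrm{dist}(Z-Z',q\bbZ)\gtrsim q,$$
because $(Z-Z')/q$ converges in law to a centered Gaussian variable of variance $1/10$ as $s\to+\infty$. This proves (\ref{eqn_anti}).

Suppose that token $y$ visits $o$ by time $n/2$, and that its first $2s$-stay lasts at most $n/2$. This event and the set $U$ attached to that stay are $\calG$-measurable, and $T\ge R$ on $U$. By Jensen's inequality, the monotonicity of $\nm\cdot$ and (\ref{eqn_anti}), we have $\bbE[\nm{F_s(y)}\,|\,\calG]\gtrsim\sqrt R\nm{1_U}$ on this event. By the strong Markov property and (\ref{eqn_complete}),
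$$\bbE\nm{F_s(y)}\gtrsim K^{(3/2+\theta-1/p)s}\,\bbP(\text{token $y$ visits $o$ by time $n/2$}).$$
Token $(0,l)$ visits $o$ by time $n/2$ whenever $l\le\max_{t\le n/2}(-h_0(t))$. Since $h_0$ is a lazy simple random walk on $\bbZ$, this maximum has expectation $\gtrsim\sqrt n$. Summing over $y$ and using Lemma \ref{lem_lower}, we obtain
$$\bbE|W_n|\gtrsim\sqrt n\,K^{(3/2+\theta-1/p)s}\asymp n^{\frac12+\frac{3/2+\theta-1/p}{8+12/p}}\ge n^{a(\theta)-1/p}\ge n^{a(\theta)-\varepsilon}.$$
\end{proof}

\section{Proof of the Instability for Simple Random Walks}\label{sec_simple}

It remains to replace weights by multiplicities, which we do by adding a finite direct factor.

\begin{proof}[Proof of Theorem \ref{thm_simple}]
We have $a\le b$ on $[0,1]$, $b(\theta)<13/16$ for $\theta<1$, and $a(\theta)\to13/16$ as $\theta\to1$. So we can choose $\theta_1<\dots<\theta_N$ in $[0,1]$, and then $\varepsilon>0$, such that
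$$b(\theta_k)+\varepsilon<a(\theta_{k+1})-\varepsilon\quad\text{for all }k<N.$$
Let $G$ be the group given by Theorem \ref{thm_main} for this $\varepsilon$. After a small perturbation of the $\theta_k$, which preserves these inequalities, all the numbers $K^{\theta_k}$ are rational. For $N=2$, we take $\theta_1=0$, $\theta_2=1$ and $\varepsilon=1/500$, and no perturbation is needed.

Let $E$ be the common support of the measures $\mu_\theta$. Each $\mu_{\theta_k}$ is proportional to a symmetric function $w_k$ on $E$ with positive integer values. Choose $d$ such that $(d+1)w_k(g)\le2^d$ for all $k$ and all $g\in E$. For each $k$ and $g$, choose a set $E_k(g)=E_k(g^{-1})\subseteq(\bbZ/2\bbZ)^d$ of cardinality $(d+1)w_k(g)$ which contains $0$ and the standard basis. Then
$$S_k=\{(g,u):g\in E,\ u\in E_k(g)\}$$
is a finite symmetric generating set of $G\times(\bbZ/2\bbZ)^d$. The uniform measure on $S_k$ projects to $\mu_{\theta_k}$. The length of $(g,u)$ with respect to $S_k$ differs by at most $2d$ from the length of $g$ with respect to $E$. Hence $L_{S_k}\asymp L_{\mu_{\theta_k}}$, and Theorem \ref{thm_main} gives the result with $a_k=a(\theta_k)-\varepsilon$ and $b_k=b(\theta_k)+\varepsilon$. For $N=2$, these values satisfy $b_1<0.76$ and $a_2>0.81$.
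\end{proof}

\end{document}
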